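# The maximal displacement of the optimal matching in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Transport the uniform measure on the flat two-dimensional torus to $n$ independent uniform points at least quadratic cost. We prove that the longest distance travelled, centered at $(\log n-\frac12\log\log n)/(2\sqrt{\pi n})$ and multiplied by $\sqrt n$, converges in law to a Gumbel variable with an independent random shift.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent uniform points of $\mathbb T=\mathbb R^2/\mathbb Z^2$, and let $\Phi_n$ be the map that carries Lebesgue measure to $\frac1n\sum_i\delta_{X_i}$ at least quadratic cost (see Section 1.1). Set
$$D_n:=\operatorname*{ess\,sup}_{x\in\mathbb T}\operatorname{dist}(x,\Phi_n(x)),\qquad \sigma:=\frac1{2\sqrt\pi},\qquad m_t:=2t-\tfrac12\log t. \tag{1.1}$$

The typical displacement is well understood. Ajtai, Komlós and Tusnády [AKT84] found its order, $\sqrt{\log n/n}$. Caracciolo, Lucibello, Parisi and Sicuro [CLPS14] proposed to approximate the displacement by the Coulomb force of the sample. This was justified for the mean cost by Ambrosio, Stra and Trevisan [AST19], and for the map, in $L^2$, in [AGT19, GHO23]. Goldman, Huesmann and Otto [GHO21] carried the linearization down to the microscopic scale, and Goldman and Huesmann [GH22] showed that mesoscopic averages of the displacement converge to a curl-free Gaussian free field. For recent results on the cost, see [AGGT26, FM26].

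Less is known about the largest displacement. Leighton and Shor [LS89] proved that the best value attainable by any matching has order $n^{-1/2}(\log n)^{3/4}$, which bounds $D_n$ from below. Upper bounds can be extracted from the local $L^\infty$ estimates of [GHO21, GH22], and moment bounds in dimension $d\ge3$ appear in [GKT26]. We have not found the first-order asymptotics of $D_n$ in this literature. Here we determine its limit law.

**Theorem 1.** *There are constants $\gamma^*,\delta,C>0$ and a non-constant random variable $Z_\infty\in(0,\infty)$ such that, for all $n\ge3$,*
$$\sup_{y\in\mathbb R}\Big|\mathbb P\big(2\sqrt{\pi n}\,D_n-\log n+\tfrac12\log\log n\le y\big)-\mathbb E\exp\big(-\gamma^*Z_\infty e^{-2y}\big)\Big|\le C(\log n)^{-\delta}.$$

**Remark 1.1.** The shift is given by a Gaussian construction. Let $W$ be white noise on $\mathbb T$, let $\Delta G=\delta_0-1$, and put $g=\sigma^{-1}\nabla G$. Define
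$$S^W_k(x):=\int_{\mathbb T\setminus B(x,e^{-k})}g(x-\xi)\,W(d\xi),\qquad \Psi_k(a):=k^{-1/2}a\,e^{2k-2a}\mathbf 1_{\{k^{1/3}\le a\le k^{2/3}\}},$$
$$Z_k:=\int_{\mathbb T}\Psi_k\big(2k-|S^W_k(x)|\big)\,dx. \tag{1.2}$$
We show that $Z_k\to Z_\infty$ in law. The nonlinearity of the problem and the discreteness of the sample therefore affect only $\gamma^*$.

**Remark 1.2.** For scalar log-correlated Gaussian fields, convergence of the maximum was proved in [BDZ16a, Mad15, DRZ17]. In our normalization their centering is $2t-\frac34\log t$. The displacement is a vector, and maximizing over its direction adds $\frac14\log t$. The same effect occurs for the modulus of planar branching Brownian motion, where Mallein [Mal15] proved tightness and Kim, Lubetzky and Zeitouni [KLZ23] proved convergence in law.

**Remark 1.3.** We use that one of the two marginals is Lebesgue measure. The matching of two independent samples is not covered.

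### 1.1. Model definition

We work at unit density, on $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$. A *configuration* of period $L$ is a nonempty locally finite subset of $\mathbb R^2$ that is invariant under a square lattice of side $L$, possibly rotated. We identify it with its counting measure $\mu$, write $\kappa$ for its density, and put $\nu=\mu/\kappa$.

By the periodic form of Brenier's theorem [Cor99], the optimal transport from Lebesgue measure to $\nu$ is described by a periodic function $\psi$. The function $\varphi(x)=|x|^2/2+\psi(x)$ is convex and piecewise affine with vertices at the atoms, and the polygon $\partial\varphi(x)$, of area $1/\kappa$, is sent to the atom $x$. Thus
$$\det(I+D^2\psi)=\nu \tag{1.3}$$
in the sense of Alexandrov. On each face of $\varphi$, the function $|\nabla\psi|$ is convex and is largest at a vertex. The maximal displacement is therefore
$$D(\mu)=\|\nabla\psi\|_\infty .$$
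For $n$ uniform points and $L=\sqrt n$, it has the law of $\sqrt n\,D_n$.

Let $\Delta G_L=\delta_0-L^{-2}$ on the torus and $g=\sigma^{-1}\nabla G_L$. The force exerted at $x$ by the atoms outside a ball is
$$S(x,\rho):=\int_{\mathbb T_L\setminus B(x,\rho)}g(x-\xi)\,\mu(d\xi).$$
For real $j\ge1$ we write
$$S_j(x):=S(x,Le^{-j}),\qquad a_j(x):=2j-|S_j(x)|. \tag{1.4}$$

### 1.2. Structure of the proof

For a Poisson configuration, $j\mapsto S_j(x)$ is close to a planar Brownian motion, and about $e^{2j}$ points can be distinguished at depth $j$. Two things prevent a direct comparison with a branching process.

First, $\nabla\psi/\sigma$ differs from the force by a term of order one, which is the order of the fluctuations in Theorem 1. A priori this term depends on the whole sample. In Section 4 we show that it is local; the sensitivity of the optimal coupling to distant points is a question raised in [GHO21]. We prove a variant of the linearization theorem of [GHO21], and then use that the difference of two solutions of (1.3) is harmonic on a planar network.

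Second, each atom acts at many locations and scales, so there is no branching property. We replace it by resampling a ball, in the manner of the Chen–Stein method [AGG89] (Section 7).

In Sections 5 and 6 we count small discs that contain a large displacement and whose force obeys a barrier, as in the modified second moment method of [Bra83, BDZ16b]. The first moment is computed by the technique of [KLZ23]. One follows the modulus, a Bessel process, confines it to a window at each end, and converts it to Brownian motion at the price of a factor depending only on the endpoints. We place the windows at distance a small power of $\log L$ from the ends, so that losses of powers of $\log\log L$ are harmless. Section 8 shows that the limit is not degenerate, and Section 9 passes from a Poisson sample to $n$ points.

## 2. Preliminaries

### 2.1. Scales and asymptotic notation

Fix $\beta\in(0,\frac1{10}]$, let $T$ be large depending on $\beta$, and set
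$$\ell=T^\beta,\quad R=e^\ell,\quad \omega=e^{-\log^2T},\quad R'=\omega R,\quad R_1=1/\omega,\quad H=\log^3T,\quad h=T^{-2}. \tag{2.1}$$
Throughout, $L=e^t$ with $t\in[T,2T]$, the integer $k$ lies in $[\ell,3\ell]$, and $|y|\le2\log T$. Except in deterministic statements, $\mu$ is a Poisson process of unit intensity on $\mathbb T_L$, and $\tilde\mu=\mu-\mathrm{Leb}$. The letters $C,c$ denote absolute positive constants.

A quantity is *negligible* if it has a deterministic bound that is $O(T^{-p})$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(e^{-pT})$ for every $p$. Both notions are uniform in all parameters other than $\beta$. In particular, $L^C$ such events may be intersected.

We write $\mathbb L\subset\mathbb T_L$ for the square grid of mesh $L/\lceil L\rceil$, and $\Theta$ for a set of $\lceil\sqrt t\,\rceil$ equally spaced unit vectors. We fix a smooth radial probability density $\eta$ supported in the unit ball, and put $\eta_s=s^{-2}\eta(\cdot/s)$.

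### 2.2. Poisson integrals

Let $K(\xi)=\xi/(\sqrt\pi|\xi|^2)$, so that $\int_{\rho<|\xi|<\rho'}K\otimes K=\log(\rho'/\rho)\,I$. The kernel $g$ is odd and is harmonic away from its pole. It satisfies $|g|\le C/|\xi|$ and $|\nabla g|\le C/|\xi|^2$. On $B(0,L/2)$, the difference $g-K$ is harmonic and $O(|\xi|/L^2)$. For $\|f\|_\infty\le C$,
$$\log\mathbb E\exp\int f\,d\tilde\mu=\int(e^f-1-f)=\frac12\int f^2+O\Big(\int|f|^3\Big). \tag{2.2}$$

Say that a random variable $X$ has *scale* $s$ if $\mathbb P(|X|>us)\le Ce^{-cu}$ for all $u>0$. By Bernstein's inequality, $\int f\,d\tilde\mu$ has scale $\|f\|_2+\|f\|_\infty$. In particular, for $|x-x'|\le\rho/2$,
$$S(x,\rho)-S(x',\rho)\quad\text{has scale}\quad(|x-x'|/\rho)^{1/2}+1/\rho. \tag{2.3}$$

**Lemma 2.1.** *Given $\rho_0\in[2,L/2]$, one can couple $\mu$ with a white noise $W$ so that the following holds for all $x$ and $\rho'\ge\rho\ge\rho_0$. Let $f$ be $g(x-\cdot)$ restricted to $\{\rho\le|x-\cdot|<\rho'\}$, or $(K*\eta_\rho)(x-\cdot)$ restricted to $B(x,\rho')$. Then $\int f\,d\tilde\mu-\int f\,dW$ has scale $\rho_0^{-1/3}(1+\log(\rho'/\rho))$.*

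*Proof.* Tile the torus by squares $\square$ of side $s\asymp\rho_0^{1/3}$. Under the quantile coupling, a centered Poisson variable of variance at least $1$ and a Gaussian of the same variance differ by a variable of scale $1$ [KMT75]. Couple $\tilde\mu(\square)$ and $W(\square)$ in this way, independently for different squares.

Let $\bar f$ be obtained by averaging $f$ on each square. Treating $\bar f$ and $f-\bar f$ separately, we find that the difference has scale $\|f\|_2/s+\|f-\bar f\|_2+\|f\|_\infty$. Finally, $\|f\|_2^2\le C(1+\log(\rho'/\rho))$, $\|f-\bar f\|_2^2\le Cs/\rho$ and $\|f\|_\infty\le C/\rho$. ∎

Define $S_j^W(x)$ as in (1.4), with $W$ in place of $\mu$. Taking $\rho_0=R_1$, we see that $S_j(x)-S_j^W(x)$ is negligible w.o.p. whenever $Le^{-j}\ge R_1$. The process $j\mapsto S_j^W(x)$ has independent increments, which are isotropic by the fourfold symmetry of the torus. It is thus a standard planar Brownian motion $\mathsf B$ observed at the times
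$$v_j=j+v_*+O(e^{-2j}),$$
where $v_*$ is a constant.

### 2.3. Discrepancy

Define
$$b(x,s):=s^{-2}\sup\Big\{\int f\,d(\nu-\mathrm{Leb}):\ f\text{ is 1-Lipschitz on $\mathbb R^2$ and vanishes off }B(x,s)\Big\}.$$
Let $b^\circ$ be the same quantity with $\mu$ in place of $\nu$. Then $|b-b^\circ|\le C|\kappa-1|(s+b)$. A configuration is *tame* if
$$|\kappa-1|\le T/L\qquad\text{and}\qquad b(x,s)\le T^2\quad\text{for all $x$ and all }s\ge1.$$

**Lemma 2.2.** *For $2\le s\le L/4$ and $u>0$,*
$$\mathbb P\big(b^\circ(x,s)>u\log s\big)\le C(\log s)\,e^{-cu\min(u,s)}.$$
*Moreover, $\mu$ is tame w.o.p.*

*Proof.* We may assume $u\ge C$. Enclose $B(x,s)$ in a square whose side $s'\in[2s,4s)$ is a power of $2$. Expand $f$ in the successive differences of its averages over dyadic subsquares. This gives
$$s^2b^\circ(x,s)\le Cs^2+C\sum_{0\le i\le\log_2s'}A_i,\qquad A_i:=2^i\sum_{\square\text{ of side }2^i}|\tilde\mu(\square)|.$$
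For $0\le\lambda\le2^{-i}$ we have $\log\mathbb Ee^{\lambda A_i}\le s'^24^{-i}(\log2+\lambda^216^i)$. The choice $\lambda=\min(u4^{-i}/2,2^{-i})$ yields $\mathbb P(A_i>us'^2)\le e^{-cu\min(u,s)}$, and the first claim follows.

W.o.p. $|\kappa-1|\le T/L$. Apply the first claim with $u=cT^2/\log s$ to all $x\in\mathbb L$ and all dyadic $s$. Comparing nested balls then covers all $x$ and $1\le s\le L/20$. For larger $s$, sum $f$ over the period lattice. This gives a $C(s/L)^2$-Lipschitz function on the torus. Subtract its mean and split it by a partition of unity into boundedly many pieces supported in balls of radius $L/20$. ∎

### 2.4. Bessel processes and ballot estimates

The variable $|\mathsf B_v|$ has density $(r/v)e^{-r^2/2v}$, and
$$\mathbb P(|\mathsf B_v|\ge r)\le e^{2v-2r}. \tag{2.4}$$
The process $|\mathsf B|$ is Markov, with transition density $\frac{r'}{s}e^{-(r^2+r'^2)/2s}I_0(rr'/s)$. By the asymptotics of the Bessel function $I_0$, for $s\in[1,2]$ this equals
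$$\Big(\frac{r'}r\Big)^{1/2}\frac{e^{-(r'-r)^2/2s}}{\sqrt{2\pi s}}\Big(1+O\Big(\frac1{rr'}\Big)\Big). \tag{2.5}$$

By reflection, a one-dimensional Brownian bridge of length $\tau$ from $a>0$ to $a'>0$ stays positive with probability
$$1-e^{-2aa'/\tau}. \tag{2.6}$$
Consequently, for a Brownian motion $\mathsf X$ started at $a>0$,
$$\mathbb P_a\big(\mathsf X>0\text{ on }[0,\tau],\ \mathsf X_\tau\le A\big)\le CaA^2\tau^{-3/2}. \tag{2.7}$$

## 3. Proof of the main theorem

The proof rests on three results. The first is deterministic. It says that distant atoms act on the displacement only through their force.

**Theorem 3.1.** *Let $\mu^0,\mu^1$ be tame configurations, with periods in $[e^T,e^{2T}]$, that coincide in $B(z,R)$. For every $x\in B(z,R')$, the oscillation over $B(x,1)$ of*
$$\xi\mapsto\psi^0(\xi)-\psi^1(\xi)-\sigma\big(S^0(z,R)-S^1(z,R)\big)\cdot\xi$$
*is negligible.*

The other two concern $P_t(y):=\mathbb P(D(\mu)/\sigma\le m_t+y)$.

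**Theorem 3.2.** *There is a number $c_T$, depending only on $T$ and $\beta$, such that for $|y|\le\log T$,*
$$-\ell^{-1/4}(1+e^{-2y})\le P_t(y)-\mathbb E\exp(-c_Te^{-2y}Z_k)\le\ell^{-1/4}. \tag{3.1}$$
*In the same range, $1-P_t(y)\le H^4e^{-2y}+1/T$.*

**Theorem 3.3.** *There is an absolute constant $C_*$ such that $c_T\ge\ell^{-C_*}$ and $\mathbb P(Z_k<k^{-C_*})\le1/k$.*

The passage to a fixed number of points uses the following.

**Proposition 3.4.** *Let $L=\sqrt n$ and $T=t$, and let $\mu_n$ consist of $n$ uniform points of $\mathbb T_L$. There is a coupling for which*
$$\mathbb P\big(|D(\mu)-D(\mu_n)|>1/t\big)\le P_t(-\log t)+1/t.$$

### 3.1. Proof of Theorem 1 (assuming the results above)

*Tails.* Let $\varepsilon=1/160$, and choose $\beta$ with $2C_*\beta\le\varepsilon$. At $y=-\varepsilon\log T$, Theorem 3.3 gives $c_Te^{-2y}Z_k\ge cT^\varepsilon$ with probability at least $1-1/k$. Theorem 3.2 then provides $\delta\in(0,1/80]$ such that
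$$P_t(-\varepsilon\log T)+1-P_t(\varepsilon\log T)\le T^{-\delta}. \tag{3.2}$$
This statement does not involve $\beta$.

*Convergence.* Now take $\beta=1/10$. For $|y|\le\varepsilon\log T$, the error in (3.1) is at most $2T^{-1/80}$. By (3.2) and monotonicity in $y$,
$$\sup_{y\in\mathbb R}\big|P_t(y)-\mathbb E\exp(-c_Te^{-2y}Z_k)\big|\le CT^{-\delta}. \tag{3.3}$$
The second term is the same for all $t\in[T,2T]$. Summing over dyadic $T$, we see that $P_t$ converges uniformly, at rate $t^{-\delta}$, to a distribution function $P_\infty$. Hence (3.3) also holds with $P_\infty$ in place of $P_t$. By the continuity theorem for Laplace transforms, $c_TZ_k$ converges in law to some $Z'\in(0,\infty)$, and $P_\infty(y)=\mathbb E\exp(-Z'e^{-2y})$. In particular $0<P_\infty'\le1$.

*The constant.* For $T'\in[T,2T]$, choose $k$ admissible for both $T$ and $T'$. Then (3.3) gives
$$\big|P_\infty(0)-P_\infty\big(\tfrac12\log(c_{T'}/c_T)\big)\big|\le CT^{-\delta},$$
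so $|\log(c_{T'}/c_T)|\le CT^{-\delta}$. Thus $c_T\to c_\infty\in(0,\infty)$, and $Z_k\to Z_\infty:=Z'/c_\infty$ in law.

For $L=\sqrt n$ we have $m_t=\log n-\frac12\log\log n+\frac12\log2$. Proposition 3.4 and (3.2) now give the bound in Theorem 1, with $\gamma^*=2c_\infty$.

*The shift is not constant.* Suppose that $Z_k\to z_0>0$ in probability. Let $V$ be one of the eight gradient fields $\pm e_i\cos2\pi x_i$, $\pm e_i\sin2\pi x_i$, $i=1,2$. Let $Z_k^V$ be computed from $W+\sigma\operatorname{div}V$. By the Cameron–Martin theorem, $Z_k^V\to z_0$ in probability as well.

The shift adds $V+o(1)$ to $S_k^W$. Write $a=2k-|S^W_k(x)|$, and let $\theta$ be the direction of $S_k^W(x)$. The integrand in (1.2) is multiplied by $e^{2\theta\cdot V}+o(1)$, unless $a$ is within $2$ of $k^{1/3}$ or $k^{2/3}$. There the density of $a$ is at most $Ce^{2a-2k-a^2/3k}$, so such points contribute $O(k^{-1/6})$ in mean. Since $\cosh2s\ge1+2s^2$, we have $\sum_Ve^{2\theta\cdot V}\ge12$. This gives $8z_0\ge12z_0$, a contradiction. ∎

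## 4. Proof of Theorem 3.1: locality of the displacement

### 4.1. Linearization

Let $u$ be a periodic solution of $\Delta u=\nu-1$, and put $U=\psi-u$. In this section, a subscript $s$ on $\psi$, $u$, $U$ or $v$ denotes convolution with $\eta_s$. Define
$$E(x,s):=\min_{p\in\mathbb R^2}s^{-2}\int_{B(x,s)}|\nabla\psi-p|^2.$$
For $r\ge1$, call $x$ *$r$-regular* if $b(x,s)\le10\,r^{4/5}s^{1/5}$ for all $s\ge r$.

The next statement is a variant of [GHO21, Theorem 1.2]. We give a direct planar proof, whose intermediate estimates are also needed later.

**Proposition 4.1.** *If $x$ is $r$-regular, then $|\nabla U_s(x)|\le Cr(r/s)^{1/15}$ for $s\ge r$, and $|\nabla\psi-\nabla u_r(x)|\le Cr$ a.e. on $B(x,r)$.*

*Proof.* Let $v$ be $\psi$ minus an affine function. For $f,\chi\in C_c^\infty$ with $\chi\ge0$, we claim that
$$\int U\Delta f=\frac12\int\operatorname{cof}(D^2f)\nabla v\cdot\nabla v, \tag{4.1}$$
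$$\int\chi|\nabla v|^2\le-2\int\chi v\,d(\nu-\mathrm{Leb})+\int v^2\Delta\chi-\int v\operatorname{cof}(D^2\chi)\nabla v\cdot\nabla v. \tag{4.2}$$
For smooth convex $\varphi$, equation (1.3) reads
$$\nu-1=\Delta v+\det D^2v=\tfrac12\operatorname{div}(\mathbf A\nabla v),$$
where $\mathbf A=I+\operatorname{cof}D^2\varphi\ge I$ is divergence free. Test this against $f$ and against $2\chi v$, and integrate by parts using $\operatorname{cof}(D^2v):D^2f=\operatorname{cof}(D^2f):D^2v$. This gives (4.1) and (4.2). The general case follows by mollifying $\varphi$, since Monge–Ampère measures are weakly continuous under locally uniform convergence.

There is a smooth $\Gamma$, supported in $B(0,2)$, with $\Delta[\Gamma(\cdot/s)]=\eta_s-\eta_{2s}$. Use its translates and their derivatives as test functions in (4.1) and in the equation for $u$. For $i=0,1,2$ we obtain
$$|\nabla^i(U_s-U_{2s})(\xi)|\le Cs^{-i}E(\xi,2s),\qquad|\nabla^i(u_s-u_{2s})(\xi)|\le Cs^{1-i}b(\xi,2s). \tag{4.3}$$

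Convexity gives $(\nabla v(\xi')-\nabla v(\xi))\cdot(\xi'-\xi)\ge-|\xi'-\xi|^2$. So if $|\nabla v(\xi)|=p$, then $|\nabla v|\ge p/4$ on a sector at $\xi$ of angle $2\pi/3$ and radius $p/4$. Hence
$$\int_{B(x,2s)}|\nabla v|^2\le\epsilon s^4\quad\Longrightarrow\quad\sup_{B(x,s)}|\nabla v|\le C(\epsilon^{1/4}+\epsilon^{1/2})s. \tag{4.4}$$

We now show that, for suitable constants $A$ and $A'$,
$$E(x,s)\le As^2(r/s)^{16/15}\qquad\text{for }s\ge A'r. \tag{4.5}$$
This holds for all large $s$, because $\nabla\psi$ is bounded. Assume it at all scales at least $2s$. Rescale lengths so that $s=1$, and write $B_\rho=B(x,\rho)$. Put $d=(r/s)^{4/5}$ and $\epsilon=Ad^{4/3}$. Then
$$b(x,\rho)\le10d\rho^{1/5},\qquad E(x,\rho)\le\epsilon\rho^{14/15}\qquad(\rho\ge2),$$
and we must prove $E(x,1)\le\epsilon$.

Choose $v$ so that $v_1$ and $\nabla v_1$ vanish at $x$. Then $\int_{B_4}|\nabla v|^2\le C\epsilon$, and (4.4) gives $|v|+|\nabla v|\le C\epsilon^{1/4}$ on $B_2$. Summing (4.3) with $i=2$ over the scales $1,2,4,\dots$ gives $|D^2v_1|\le C(\epsilon+d)$ on $B_2$. Hence $|v_1|\le C(\epsilon+d)$ there.

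For dyadic $\vartheta<1$, (4.3) with $i=0$ gives $|v_\vartheta-v_1|\le C\vartheta^{-2}(\epsilon+d)$ on $B_2$. Also $\|v-v_\vartheta\|_{L^2(B_2)}\le C\vartheta\epsilon^{1/2}$. Apply (4.2) with a cutoff between $B_1$ and $B_2$:
$$E(x,1)\le C\big(\epsilon^{1/4}d+\vartheta^2\epsilon+\vartheta^{-4}(\epsilon+d)^2+\epsilon^{5/4}\big).$$
Here $d=(\epsilon/A)^{3/4}$. Choose $\vartheta$ small and $A$ large, and then $A'$ so large that $\epsilon$ is small. The right side is then at most $\epsilon$, which proves (4.5).

With a larger constant, (4.5) holds for all $s\ge r$. Summing (4.3) with $i=1$ gives the first assertion. The second then follows from (4.4). ∎

### 4.2. The difference of two solutions

The second half of the next proof is the length–area argument used for orthodiagonal maps in [GJN20]. For the relation between planar networks and the linearized Monge–Ampère equation, see also [BCLR25]. Balls are centered at the origin.

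**Lemma 4.2.** *Let $f_0,f_1$ be convex functions on $\mathbb R^2$, piecewise affine with locally finitely many pieces, that have the same Monge–Ampère measure on $B_\rho$. Suppose that $|p-\xi|\le d$ whenever $\xi\in B_\rho$ and $p\in\partial f_i(\xi)$. There is an absolute $\alpha>0$ such that, for $d\le s\le\rho$,*
$$\operatorname*{osc}_{B_s}(f_0-f_1)\le C(s/\rho)^\alpha\operatorname*{osc}_{B_\rho}(f_0-f_1).$$

*Proof.* It suffices to consider $100d\le s\le\rho/10$. Let $f=(f_0+f_1)/2$ and $w=f_0-f_1$. The vertices and edges of $f$ form a planar graph, and $w$ is affine on its faces. Faces that meet $B_{\rho/2}$ have diameter at most $2d$.

Each vertex $a\in B_{\rho/2}$ has a cell $a^*=\partial f(a)$, a polygon within distance $d$ of $a$. These cells tile a region containing $B_{\rho/3}$. An edge $e=ab$ is dual to the common side $e^*$ of $a^*$ and $b^*$, and the outer normal of $a^*$ along $e^*$ is $(b-a)/|e|$. Put $c_e=|e^*|/|e|$. Since $|e^*|$ is the jump of $\nabla f$ across $e$,
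$$\sum_{e\subset B_s}|e||e^*|\le\Delta f(B_s)\le Cs^2. \tag{4.6}$$

The support function of $\partial f_i(a)$ in the direction $(b-a)/|e|$ equals $(f_i(b)-f_i(a))/|e|$. Let $V(\cdot,\cdot)$ denote mixed area. As $a^*=\frac12(\partial f_0(a)+\partial f_1(a))$,
$$\sum_{b\sim a}c_{ab}\big(w(b)-w(a)\big)=2V(a^*,\partial f_0(a))-2V(a^*,\partial f_1(a))=|\partial f_0(a)|-|\partial f_1(a)|=0.$$
So $w$ is harmonic for the conductances $c_e$.

Let $\mathcal E(s)=\sum_{e\subset B_s}c_e(\nabla_ew)^2$ and $\mathcal O(s)=\operatorname{osc}_{B_s}w$, and normalize $w(0)=0$. Take a $1/s$-Lipschitz cutoff $\chi$ between $B_s$ and $B_{2s}$. Harmonicity and (4.6) give
$$\mathcal E(s)\le\sum_ec_e\big(\nabla_e(\chi w)\big)^2=\sum_{e=ab}c_e\,w(a)w(b)(\nabla_e\chi)^2\le C\mathcal O(3s)^2. \tag{4.7}$$

For the reverse bound, let $\tau\in[2s,3s]$. By the maximum principle, $\mathcal O(s)$ is at most the oscillation of $w$ over the vertices whose cells meet $\partial B_\tau$. Walking around this circle, we get for a.e. $\tau$
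$$\mathcal O(s)\le\sum_e\#(e^*\cap\partial B_\tau)\,|\nabla_ew|.$$
Integrate in $\tau$, using $\int\#(e^*\cap\partial B_\tau)\,d\tau\le|e^*|$. By Cauchy–Schwarz and (4.6),
$$\mathcal O(s)^2\le C\big(\mathcal E(4s)-\mathcal E(s)\big).$$
Summing over $s,4s,\dots,4^{N-1}s$ and using (4.7) gives $N\mathcal O(s)^2\le C\mathcal O(4^{N+1}s)^2$. For a fixed large $N$, therefore, $\mathcal O(s)\le\frac12\mathcal O(4^{N+1}s)$. The lemma follows by iteration. ∎

### 4.3. Proof of Theorem 3.1

Consider first one tame configuration, and put $r=T^2$. Every point is $r$-regular. By (4.3), for $s\ge1$,
$$|\nabla u_s-\nabla u_{2s}|\le Cr,\qquad|D^2u_s|\le Cr/s. \tag{4.8}$$
Since $\nabla u_s$ is periodic with mean zero, (4.8) and Proposition 4.1 give
$$\|\nabla u_s\|_\infty+\|\nabla\psi\|_\infty\le CT^3. \tag{4.9}$$
We have $\kappa\nabla u_s=\sigma\,g*\eta_s*\mu$, and $g*\eta_s=g$ outside $B(0,s)$. Tameness also gives $\mu(B(x,R))\le CR^2$. So for $1\le s\le\rho\le R$,
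$$\sigma^{-1}\nabla u_s(x)=S(x,\rho)+\int_{B(x,\rho)}(K*\eta_s)(x-\xi)\,\mu(d\xi)+O(e^{-T/2}). \tag{4.10}$$

By (4.8) and Proposition 4.1, $\nabla\psi$ oscillates by at most $Cr\log s$ on any ball of radius $s\ge r$. Thus $E(\xi,s)\le Cr^2\log^2s$. For $s=2^jr$, (4.3) now gives
$$|U_r-U_s|\le Cr^2\log^3s,\qquad|\nabla U_s|\le Cr^2s^{-1}\log^2s.$$
Also $|\psi-\psi_r|\le Cr^2$. Taking $s\asymp R_1$, we conclude that
$$\operatorname*{osc}_{B(x,R_1)}(\psi-u_r)\le T^5. \tag{4.11}$$

Now consider both configurations, and let $p=\sigma(S^0(z,R)-S^1(z,R))$. For $\xi\in B(z,2R')$, (4.10) with $\rho=R/2$ shows that
$$\nabla(u^0_r-u^1_r)(\xi)=\nabla(u^0_{R/2}-u^1_{R/2})(\xi)+O(e^{-T/2}).$$
By (4.8), replacing $\xi$ by $z$ on the right costs $O(r\omega)$. By (4.10) with $\rho=R$, the result is $p+O(r\omega)$. Together with (4.11), this shows that $\psi^0-\psi^1-p\cdot\xi$ oscillates by at most $CT^5$ on $B(x,R_1)$.

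Move the origin to $x$, and set
$$f_0=\varphi^0-\nabla u_r^0(0)\cdot\xi,\qquad f_1=\sqrt{\kappa^1/\kappa^0}\,\big(\varphi^1-\nabla u_r^1(0)\cdot\xi\big).$$
These functions satisfy the hypotheses of Lemma 4.2 with $\rho=R_1$ and $d=T^3$. The oscillation of $f_0-f_1-(\psi^0-\psi^1-p\cdot\xi)$ is $O(T^2)$ on $B_{R_1}$ and negligible on $B_1$. The lemma gives $\operatorname{osc}_{B_1}(f_0-f_1)\le C(T^3\omega)^\alpha T^5$, which is negligible. ∎

## 5. Proof of Theorem 3.2: a modified second moment method

### 5.1. Notation

For a set $Q$ and a unit vector $\theta$, let
$$F(Q,\theta):=\sup_{x\in Q}\frac{\psi(x+h\theta)-\psi(x)}{\sigma h},\qquad F(Q):=\max_\theta F(Q,\theta),\qquad M:=F(\mathbb T_L).$$
Convexity of $\varphi$ gives
$$M\le D(\mu)/\sigma\le M+Ch. \tag{5.1}$$

To retain rotational symmetry, we cover most of the torus by discs. Tile all but a fraction $O(R'/L)$ of it by squares of side $R'$, called *blocks*. Fill every block in the same way, as follows. At stage $i\ge1$, divide it into squares of side $R'\lceil T\rceil^{-i}$. In each square that misses the earlier discs, place a concentric disc whose radius is a quarter of the side.

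The squares that meet the boundary of an earlier disc occupy a fraction $O(1/T)$ of the block. So each stage multiplies the uncovered fraction by at most $1-\pi/16$, up to an additive $O(1/T)$. After $C\log T$ stages we have a family $\mathcal Q$ of discs that covers all but a fraction $O(1/T)$ of the torus. Its radii and mutual distances are at least $R\omega^C$.

For $Q\in\mathcal Q$ with center $z_Q$, let $\theta_Q$ be the direction of $S(z_Q,R)$, and set
$$\Lambda_Q(\theta):=F(Q,\theta)-\theta\cdot S(z_Q,R).$$
Let $\Lambda_Q^*$ have the law of $\Lambda_Q(e_1)$ for a disc of the same radius in the torus of side $e^T$. This law does not depend on $t$.

Put
$$y_t=y-\tfrac12\log t,\qquad w(x)=a_{t-\ell}(x)+y_t,\qquad J=\{k,k+1,\dots,\lfloor t-\ell\rfloor-1\}\cup\{t-\ell\}.$$
A point $x$ is *good* if
$$a_k(x)\in[k^{1/3},k^{2/3}],\qquad a_j(x)\in[H,j]\ \text{ for all }j\in J,\qquad w(x)\in[\ell^{1/3},\ell^{2/3}]. \tag{5.2}$$
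Define
$$I_Q:=\mathbf 1\big\{z_Q\text{ is good},\ \Lambda_Q(\theta_Q)>2\ell+w(z_Q)\big\},\qquad\Xi:=\sum_{Q\in\mathcal Q}I_Q. \tag{5.3}$$
The second condition in $I_Q$ is equivalent to $F(Q,\theta_Q)>m_t+y$.

Let $\mathcal G_Q$ be generated by $\mu$ outside $B(z_Q,Le^{-k})$, and put $p_Q=\mathbb E[I_Q\mid\mathcal G_Q]$. We will approximate $p_Q$ by
$$q_Q:=c_Q\,e^{-2y}(R/L)^2\,\Psi_k(a_k(z_Q)),\qquad c_Q:=\sqrt{\frac2\pi}\int_{\ell^{1/3}}^{\ell^{2/3}}we^{2w}\,\mathbb P(\Lambda_Q^*>2\ell+w)\,dw. \tag{5.4}$$
Finally, let $c_T:=\omega^{-2}\sum c_Q$, the sum running over the discs of one block.

### 5.2. The three estimates

**Proposition 5.1.** *We have*
$$\mathbb P(M>m_t+y)\le CH^3e^{-2y}+CT^{-2},$$
$$\mathbb P\big(M>m_t+y+T^{-1/2},\ \Xi=0\big)\le CH^6\ell^{-1/2}e^{-2y}+CT^{-2}.$$

**Proposition 5.2.** *We have $c_Q\le C\ell^2|Q|/R^2$ and $\sum_Q\mathbb Eq_Q\le T^C$. Moreover, $\sum_Q\mathbb E\big(|p_Q-q_Q|-CH\ell^{-1/3}q_Q\big)_+$ is negligible.*

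**Proposition 5.3.** *We have $\mathbb P(\Xi=0)=\mathbb E\exp(-\sum_Qq_Q)+O(H\ell^{-1/3})$.*

*Proof of Theorem 3.2.* Use Lemma 2.1 with $\rho_0=Le^{-k}$, and realize $Z_k$ on $\mathbb T_L$ by scaling. If $x$ lies in the block of $Q$, then $|S_k(z_Q)-S_k^W(x)|\le L^{-1/4}$ w.o.p. On its support, $\Psi_k$ and its derivative are bounded by $Ce^{2k}$, and $|S_k^W(x)|$ has a bounded density. Hence
$$\mathbb E\big|\Psi_k(a_k(z_Q))-\Psi_k(2k-|S_k^W(x)|)\big|\le Ce^{2k}L^{-1/4}.$$
It follows that $\mathbb E|\sum_Qq_Q-c_Te^{-2y}Z_k|$ is negligible. By Proposition 5.3,
$$\mathbb P(\Xi=0)=\mathbb E\exp(-c_Te^{-2y}Z_k)+O(H\ell^{-1/3}).$$
By (5.1) and Proposition 5.1,
$$P_t(y)\le\mathbb P(\Xi=0)\le P_t(y+2T^{-1/2})+CH^6\ell^{-1/2}e^{-2y}+CT^{-2}.$$
Since $\mathbb E\exp(-c_Te^{-2y}Z_k)$ is 1-Lipschitz in $y$, (3.1) follows. The tail bound follows from (5.1) and the first part of Proposition 5.1. ∎

## 6. Proofs of Propositions 5.1 and 5.2: a first moment analysis

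### 6.1. The smallest scales

Let $r(x)$ be the least $r\in\{4,8,16,\dots\}$ such that $b^\circ(x,s)\le r^{4/5}s^{1/5}$ for all dyadic $s\in[r,R_1]$. If $\mu$ is tame, then $x$ is $r(x)$-regular. Lemma 2.2 gives
$$\mathbb P\big(b^\circ(x,s)>r^{4/5}s^{1/5}\big)\le Ce^{-cr^{8/5}s^{1/5}}\quad(r\le s\le R_1),\qquad\mathbb P(r(x)>r)\le Ce^{-cr^{8/5}}. \tag{6.1}$$

**Lemma 6.1.** *(i) There are variables $Y(x,\theta)$, determined by $\mu$ in $B(x,R_1)$, with $\mathbb Ee^{\lambda Y(x,\theta)}\le CR_1^{\lambda^2/2}$ for $0\le\lambda\le4$, such that for tame $\mu$,*
$$\theta\cdot\big(\nabla\psi/\sigma-S(x,R_1)\big)\le Y(x,\theta)\quad\text{a.e. on }B(x,2).$$

*(ii) There are variables $Y_Q(\theta)$, determined by $\mu$ in $B(z_Q,R)$, with $\mathbb Ee^{2Y_Q(\theta)}\le C|Q|R^2$, such that w.o.p.*
$$\theta\cdot\big(\nabla\psi/\sigma-S(z_Q,R)\big)\le Y_Q(\theta)\quad\text{a.e. within distance $h$ of }Q.$$

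*Proof.* (i) Set
$$Y(x,\theta)=\int_{B(x,R_1)}\theta\cdot(K*\eta_{r(x)})(x-\xi)\,\mu(d\xi)+Cr(x).$$
The inequality follows from Proposition 4.1 and (4.10).

For fixed $r$, the kernel $K*\eta_r$ is odd, is bounded by $C/r$, and equals $K$ times a radial factor in $[0,1]$. By (2.2), the event $r(x)=4$ contributes at most $CR_1^{\lambda^2/2}$ to the moment.

If $r(x)=2r\ge8$, then the first event in (6.1) occurs for some dyadic $s\ge r$. Use Cauchy–Schwarz inside $B(x,s)$ and independence outside it. This pair $(r,s)$ contributes at most
$$CR_1^{\lambda^2/2}s^{\lambda^2}\exp\big(Cr-cr^{8/5}s^{1/5}\big).$$
Summing over dyadic $r\le s$ proves (i).

(ii) Write $z=z_Q$. Let $Y_Q(\theta)$ be the maximum, over $x\in\mathbb L$ within distance $1$ of $Q$, of
$$1+Y(x,\theta)+\int_{B(z,R)\setminus B(x,R_1)}\theta\cdot g(x-\xi)\,\tilde\mu(d\xi).$$
The integral differs from $\theta\cdot(S(x,R_1)-S(z,R))$ by a variable of scale $\omega$, which gives the inequality. It is independent of $Y(x,\theta)$, so (2.2) and (i) give the moment bound. ∎

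Part (ii) implies that
$$\mathbb P(\Lambda_Q^*>2\ell+w)\le C|Q|R^{-2}e^{-2w}\qquad(0\le w\le2\ell^{2/3}). \tag{6.2}$$
Part (i) implies that, for tame $\mu$ and $0<A\le3t$,
$$F(B(x,1))>A\quad\Longrightarrow\quad\theta\cdot S(x,R_1)+Y(x,\theta)\ge A-C\ \text{ for some }\theta\in\Theta. \tag{6.3}$$

### 6.2. Proof of Proposition 5.1

*An upper barrier.* Let $t_1=t-\log R_1$ and $J_1=\{1,\dots,\lfloor t_1\rfloor\}\cup\{t-\ell,t_1\}$. With probability at least $1-CT^{-2}$,
$$a_j(x)\ge-7\log T\qquad\text{for all }x\in\mathbb L,\ j\in J_1. \tag{6.4}$$
To see this, take at depth $j$ a net of mesh $Le^{-j}T^{-4}$. It has $O(T^8e^{2j})$ points. By Lemma 2.1 and (2.4), each of them has $a_j<-6\log T$ with probability at most $CT^{-12}e^{-2j}$. By (2.3), passing from the net to $\mathbb L$ costs at most $1$ w.o.p.

*One point.* Fix $x\in\mathbb L$ and $\theta\in\Theta$. Let $\mathcal A$ be the event that (6.4) holds at $x$ and that $\theta\cdot S(x,R_1)+Y(x,\theta)\ge m_t+y-C$. Call $x$ *very good* if all inequalities in (5.2) hold with margin $1$. We claim that
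$$\mathbb P(\mathcal A)\le\frac{CH^3e^{-2y}}{L^2\sqrt t},\qquad\mathbb P(\mathcal A,\ x\text{ is not very good})\le\frac{CH^6\ell^{-1/2}e^{-2y}}{L^2\sqrt t}. \tag{6.5}$$

By Lemma 2.1, we may replace $(S_j(x))_{j\in J_1}$ by $(\mathsf B_{v_j})_{j\in J_1}$, with $\mathsf B$ independent of $Y(x,\theta)$. Put $v=v_{t_1}$ and $\mathsf X_s=2s-\theta\cdot\mathsf B_s$. Under the measure $\tilde{\mathbb P}$ defined by $d\mathbb P=e^{2\mathsf X_v-2v}\,d\tilde{\mathbb P}$, the processes $\mathsf X$ and $\theta^\perp\cdot\mathsf B$ are independent standard Brownian motions on $[0,v]$.

On $\mathcal A$ we have $\mathsf X_v\le\zeta$, where $\zeta:=Y(x,\theta)-2\log R_1-y_t+C$. Lemma 6.1 gives
$$\mathbb Ee^{2\zeta}\le CR_1^{-2}te^{-2y},\qquad\mathbb E[e^{2\zeta};\zeta>H]\le e^{-H}\mathbb Ee^{3\zeta}\le e^{-H/2}.$$
So for any event $\mathcal H$ determined by $\mathsf B$ on $[0,v]$,
$$\mathbb P(\mathcal A\cap\mathcal H)\le\frac{Cte^{-2y}}{L^2}\Big[\tilde{\mathbb P}\big(\mathcal H,\ \min_{j\in J_1}\mathsf X_{v_j}\ge-H,\ \mathsf X_v\le H\big)+\text{negligible}\Big].$$

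Discarding an event of negligible $\tilde{\mathbb P}$-probability, we may also assume the following:

- $\mathsf X\ge-2H$ on $[0,v]$;
- $|\mathsf X_{v_j}|$ and $|\theta^\perp\cdot\mathsf B_{v_j}|$ are at most $\sqrt j\log T$ for all $j\in J_1$;
- $|\mathsf X_{v_{t-\ell}}-\mathsf X_v|\le\sqrt\ell\log T$.

The first bound in (6.5) now follows from (2.7).

These conditions imply that $a_j(x)=\mathsf X_{v_j}+O(\log^2T)$ for $j\in J$, and that the upper bounds in (5.2) hold with margin. If $x$ is not very good, then at least one of the following occurs:
$$\mathsf X_{v_k}\le2k^{1/3},\qquad\mathsf X_{v_{t-\ell}}\le2\ell^{1/3},\qquad\min_{j\in J}\mathsf X_{v_j}\le2H.$$
For $A\ge H$, two applications of (2.7) give
$$\tilde{\mathbb P}\big(\mathsf X\ge-2H\text{ on }[0,v],\ \mathsf X_s\le A,\ \mathsf X_v\le H\big)\le CH^3A^3s^{-3/2}(v-s)^{-3/2}.$$
The three cases therefore contribute at most $CH^6\ell^{-1/2}t^{-3/2}$ in total. This proves (6.5).

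*Conclusion.* By (6.3), summing the first bound in (6.5) over $\mathbb L\times\Theta$ gives the first assertion.

Only $O(L^2/T)$ points of $\mathbb L$ lie within distance $1$ of the uncovered region. So, outside an event of the probability allowed in the second assertion, $M>m_t+y$ forces the maximum to be attained in a disc $Q$, within distance $1$ of a very good point of $\mathbb L$. By (2.3), $z_Q$ is then good w.o.p.

By (2.4), $\mathbb P(z_Q\text{ is good})\le C(R/L)^2e^{4\ell^{2/3}}$. This event is independent of $Y_Q$. By Lemma 6.1(ii), the expected number of discs with a good center and with $\max_{i,\pm}Y_Q(\pm e_i)>T^{1/4}/2$ is negligible. We may thus assume that $|\nabla\psi/\sigma-S(z_Q,R)|\le T^{1/4}$ within distance $h$ of $Q$. Since $|S(z_Q,R)|\ge T/2$, every unit vector $\theta$ satisfies
$$F(Q,\theta)\le F(Q,\theta_Q)+T^{1/4}|\theta-\theta_Q|-\tfrac T4|\theta-\theta_Q|^2\le F(Q,\theta_Q)+T^{-1/2}.$$
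Hence $M>m_t+y+T^{-1/2}$ implies $I_Q=1$. ∎

### 6.3. Proof of Proposition 5.2

**Lemma 6.2.** *Fix $Q$, with center $z$. On an enlarged probability space there are a planar Brownian motion $\mathsf B$ and a copy $\Lambda^*$ of $\Lambda_Q^*$ such that $\mathsf B$, $\Lambda^*$ and $\mathcal G_Q$ are independent, and w.o.p. the differences*
$$S_j(z)-S_k(z)-\mathsf B_{j-k}\quad(j\in J),\qquad\Lambda_Q(\theta_Q)-\Lambda^*$$
*are negligible.*

*Proof.* The increments $S_j(z)-S_k(z)$ depend only on $\mu$ in $B(z,Le^{-k})\setminus B(z,R)$. By Lemma 2.1 and $v_j-v_k=j-k+O(e^{-2k})$, we can construct $\mathsf B$ from these increments and extra randomness.

Rotate $\mu$ about $z$ so that $\theta_Q$ becomes $e_1$. The angle is determined by $\mu$ outside $B(z,R)$. The rotated process inside this ball is therefore Poisson and independent of the outside. Complete it with independent Poisson points to a configuration of period $e^T$, and let $\Lambda^*$ be the value of $\Lambda_Q(e_1)$ for that configuration. Both configurations are tame w.o.p., so Theorem 3.1 applies. ∎

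Given a negligible $\epsilon$, call $Q$ *critical* if the value of $I_Q$ can be altered by moving each of the numbers $a_j(z_Q)$, $j\in J$, and $\Lambda_Q(\theta_Q)$ by at most $\epsilon$.

**Lemma 6.3.** *The expected number of critical discs is negligible.*

*Proof.* Enlarge $\epsilon$ and use Lemmas 2.1 and 6.2. We may then assume that $S_j(z_Q)=\mathsf B_{v_j}$ for $j\in J$, and that $\Lambda_Q(\theta_Q)=\Lambda^*$ is independent of $\mathsf B$. On $[0,2\ell^{2/3}]$, the variable $w=w(z_Q)$ has density at most $T^C(R/L)^2e^{2w}$.

A critical disc has $w$ within $\epsilon$ of its window and $\Lambda^*\ge2\ell+w-2\epsilon$. In addition, one of the following holds:

- $|\Lambda^*-2\ell-w|\le2\epsilon$;
- $w$ is within $\epsilon$ of an end of its window;
- for some $j\in J$ with $j\le t-\ell-1$, $|\mathsf B_{v_j}|$ is within $\epsilon$ of one of at most four prescribed values in $[0,2t]$.

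Given $\mathsf B_{v_{t-\ell}}$, each $\mathsf B_{v_j}$ in the last case has a bounded density, so that case has conditional probability at most $CT^2\epsilon$. By (6.2), each of the three cases has probability at most $T^C\epsilon|Q|/L^2$. Now sum over $Q$. ∎

*Proof of Proposition 5.2.* The bound on $c_Q$ follows from (6.2). By (2.4) and Lemma 2.1, $\mathbb E\Psi_k(a_k(z_Q))\le Ck$, which bounds $\sum_Q\mathbb Eq_Q$.

Let $I_Q^*$ be the indicator (5.3) computed from $S_k(z_Q)+\mathsf B_{j-k}$ and $\Lambda^*$, and let $p_Q^*=\mathbb E[I_Q^*\mid\mathcal G_Q]$. By Lemmas 6.2 and 6.3, $\sum_Q\mathbb E|p_Q-p_Q^*|$ is negligible. It remains to show that $p_Q^*=(1+O(H\ell^{-1/3}))q_Q$. Both sides vanish unless $a:=a_k(z_Q)$ lies in $[k^{1/3},k^{2/3}]$.

Under (5.2), the modulus at depth $j$ is at least $j$. Multiply the densities (2.5) along $J$. The square roots telescope, and the errors combine to $1+O(1/k)$. So we may treat $(a_j)_{j\in J}$ as a Brownian motion with drift $2$, at the price of a factor
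$$\Big(\frac{2(t-\ell)-a_{t-\ell}}{2k-a}\Big)^{1/2}\big(1+O(1/k)\big)=\sqrt{t/k}\,\big(1+O(\ell^{-1/3})\big).$$

Let $\tau=t-\ell-k$. The density of this Brownian motion at the endpoint $a'=w-y_t$ is
$$\frac{e^{-(2\tau+a-a')^2/2\tau}}{\sqrt{2\pi\tau}}=\frac{1+O(\ell^{-1/3})}{\sqrt{2\pi t}}\,(R/L)^2\,e^{2k-2a}\,t\,e^{2w-2y}.$$

Given the endpoints, the constraints $a_j\le j$ fail with negligible probability. A path with $a_j\ge H$ on $J$ becomes negative in between with negligible probability. Apply (2.6) with barriers at $0$ and at $H$. The middle condition in (5.2) then has conditional probability
$$\big(1+O(H\ell^{-1/3})\big)\frac{2aw}t.$$

Multiply these three factors by $\mathbb P(\Lambda^*>2\ell+w)$ and integrate over $w\in[\ell^{1/3},\ell^{2/3}]$. The powers of $t$ cancel, and the result is $(1+O(H\ell^{-1/3}))q_Q$. ∎

## 7. Proof of Proposition 5.3: a second moment analysis

Call two distinct discs *neighbors* if their centers are within $Le^{-k}/\omega$ of each other.

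**Lemma 7.1.** *The sum of $\mathbb E[I_QI_{Q'}]$ over pairs of neighbors is negligible.*

*Proof.* Suppose that $\mu$ is tame and $I_Q=I_{Q'}=1$. Then the conclusion of (6.3), with $A=m_t+y$, holds for some $(x,\theta)$ and $(x',\theta')$ in $\mathbb L\times\Theta$, where $x$ and $x'$ are within distance $1$ of $Q$ and $Q'$ respectively.

Put $d=|x-x'|$. Since $R\omega^C\le d\le2Le^{-k}/\omega$, there is $j\in J$ with $|j-\log(L/d)|\le C\log^2T$. By (5.2) and (2.3), w.o.p. $|S_j(x')|\le2j-H+1$. Hence the variable
$$\Sigma:=\theta\cdot S(x,R_1)+\theta'\cdot\big(S(x',R_1)-S_j(x')\big)+Y(x,\theta)+Y(x',\theta')$$
is at least $4t-2j+H-C\log T$.

Write the first two terms of $\Sigma$ as $\int f\,d\tilde\mu$. The cross term in $\int f^2$ is at most
$$C\int_{B(x',Le^{-j})}\frac{d\xi}{|x-\xi||x'-\xi|}\le C\log^2T.$$
So $\int f^2\le2t-j+C\log^2T$. Apply (2.2) outside $B(x,R_1)\cup B(x',R_1)$. Inside these two disjoint balls, apply Cauchy–Schwarz, (2.2) and Lemma 6.1(i). This gives $\mathbb Ee^{2\Sigma}\le\exp(4t-2j+C\log^2T)$.

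By Markov's inequality, the lower bound on $\Sigma$ has probability at most
$$\exp(-4t+2j-2H+C\log^2T)\le e^{-H}L^{-2}d^{-2}.$$
Summing over $x,x',\theta,\theta'$ gives $CT^2e^{-H}$. ∎

*Proof of Proposition 5.3.* We have $\Psi_k\le e^{2k-k^{1/3}}$ and $c_Q\le C\ell^2|Q|/R^2$. Hence, for every $Q$,
$$q_Q+\sum_{Q'\text{ neighbor of }Q}q_{Q'}\le C\ell^2e^{-2y}\omega^{-2}e^{-k^{1/3}}, \tag{7.1}$$
which is negligible. By Proposition 5.2, $\mathbb E\Xi\le T^C$.

Let $\upsilon_Q$ be independent uniform variables on $[0,1]$, and put $I_Q'=\mathbf 1\{\upsilon_Q\le q_Q\}$. By (7.1), $\mathbb E\prod_Q(1-I_Q')$ differs negligibly from $\mathbb E\exp(-\sum_Qq_Q)$.

We now also call $Q$ critical if $I_Q'$ can be altered by moving $a_k(z_Q)$ by at most $\epsilon$. Lemma 6.3 remains true. Indeed, in the Gaussian approximation $a_k(z_Q)$ has density at most $Ce^{2a-2k}$ near its window, so the oscillation of $\Psi_k$ over $[a_k-\epsilon,a_k+\epsilon]$ has negligible mean.

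Order the discs, and set
$$\Pi_Q=\prod_{Q'<Q}(1-I_{Q'})\prod_{Q'>Q}(1-I_{Q'}').$$
Let $\hat\Pi_Q$ be the same product after $\mu$ has been resampled in $B(z_Q,Le^{-k})$. Then $\mathbb E[I_Q\hat\Pi_Q]=\mathbb E[p_Q\Pi_Q]$ and $\mathbb E[I_Q'\Pi_Q]=\mathbb E[q_Q\Pi_Q]$. Telescoping gives
$$\mathbb P(\Xi=0)-\mathbb E\prod_Q(1-I_Q')=\sum_Q\mathbb E\big[(q_Q-p_Q)\Pi_Q\big]+\sum_Q\mathbb E\big[I_Q(\hat\Pi_Q-\Pi_Q)\big]. \tag{7.2}$$
Since $\sum_QI_Q'\Pi_Q\le1$, Proposition 5.2 shows that the first sum is $O(H\ell^{-1/3})$. We show that the second is negligible.

*Neighbors.* Consider the event that $I_Q=1$ and that some neighbor $Q'$ has $I_{Q'}=1$ or $I'_{Q'}=1$, before or after resampling. We sum its probability over $Q$.

- For $I_{Q'}$ before resampling, Lemma 7.1 applies.
- For $I'_{Q'}$, before or after, the sum is at most $\mathbb E\Xi$ times the bound in (7.1).
- For $I_{Q'}$ after resampling, the sum equals $\sum_Q\mathbb E[p_Q\mathbf 1\{I_{Q'}=1\text{ for some neighbor }Q'\}]$. By Proposition 5.2 we may bound $p_Q$ by $2q_Q$, up to a negligible total error. Then sum first over $Q$, using (7.1).

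All three contributions are negligible.

*Other discs.* Suppose that $Q'\ne Q$ is not a neighbor of $Q$. Resampling changes the vectors $S_j(z_{Q'})$, $j\in J$, by a common variable of scale $\omega$. It leaves $B(z_{Q'},R)$ untouched, so by Theorem 3.1 it changes $\Lambda_{Q'}(\cdot)$ negligibly w.o.p. If $z_{Q'}$ is good before or after resampling, then $\theta_{Q'}$ also moves negligibly. By (4.9), $\Lambda_{Q'}$ is then $T^C$-Lipschitz in $\theta$. Hence, for a suitable negligible $\epsilon$, w.o.p. the indicators $I_{Q'}$ and $I'_{Q'}$ change only if $Q'$ is critical.

Consider the discs $Q$ with $I_Q=1$ and $\hat\Pi_Q\ne\Pi_Q$ that have not yet been accounted for. If there is one, then some disc is critical. For each such $Q$, one of the two products equals $1$, so every $Q'<Q$ with $I_{Q'}=1$ is critical. Thus all these discs except the last are critical, and their number is at most twice the number of critical discs. By Lemma 6.3, the second sum in (7.2) is negligible. ∎

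## 8. Proof of Theorem 3.3: lower bounds

Both bounds come from one rough second moment estimate. Let $W$ be white noise on $\mathbb R^2$, let $N$ be a large integer, and set
$$\mathsf X_j(x)=\int_{e^{-j}\le|x-\xi|<1}K(x-\xi)\,W(d\xi),\qquad\mathsf X_*(x)=\int_{|x-\xi|<e^{-N}}(K*\eta_{e^{-N}})(x-\xi)\,W(d\xi).$$
Superscripts denote coordinates.

**Lemma 8.1.** *Let $Q$ be a disc of radius at most $1$, and let $|w|\le2\sqrt N$. Let $A$ be the set of $x\in Q$ such that $\mathsf X_j^1(x)\le2j+w_++2$ for $j=0,\dots,N$, and*
$$\mathsf X_N^1(x)-2N\in[w,w+1],\qquad|\mathsf X_N^2(x)|\le\sqrt N,\qquad\mathsf X_*^1(x)\ge0.$$
*Then*
$$\mathbb P\big(|A|\ge cN^{-2}|Q|e^{-2N-2w}\big)\ge cN^{-4}|Q|e^{-2w_+}.$$

*Proof.* For fixed $x$, $\mathsf X_j(x)$ is a planar Brownian motion independent of $\mathsf X_*(x)$. By (2.6), $\mathbb E|A|\ge cN^{-3/2}|Q|e^{-2N-2w}$.

For $x,x'\in Q$, let $j$ be $\lfloor-\log|x-x'|\rfloor$ truncated to $[0,N]$. If both points lie in $A$, then
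$$\mathsf X_N^1(x)+\mathsf X_N^1(x')-\mathsf X_j^1(x')\ge4N-2j+2w-w_+-2.$$
The left side is a centered Gaussian of variance $2N-j+O(1)$. So this event has probability at most $Ce^{-4N+2j-4w+2w_+}$. Integrating gives $\mathbb E|A|^2\le CN|Q|e^{-4N-4w+2w_+}$, and the Paley–Zygmund inequality concludes the proof. ∎

*The bound on $c_T$.* Work on the torus of side $e^T$, and let $Q$ be a disc of the first stage. Put $N=\lfloor\ell-50\log\ell\rfloor$ and $s=Re^{-N}\asymp\ell^{50}$. Couple $\mu$ and $W$ by Lemma 2.1 with $\rho_0=s$.

Scale by $R$, and apply Lemma 8.1 with $w=2\sqrt N$ to the concentric disc of half the radius. With probability at least $cN^{-4}|Q|R^{-2}e^{-4\sqrt N}\ge e^{-\ell}$, that disc contains a set of area at least $e^{-3\ell}$ on which
$$\int_{B(x,R)}e_1\cdot(K*\eta_s)(x-\xi)\,W(d\xi)\ge2N+2\sqrt N.$$

For each fixed $x\in Q$, the following hold with probability at least $1-e^{-\ell^2}$:

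- $\mu$ is tame and $r(x)\le\ell^2$, by Lemma 2.2 and (6.1);
- $|S(x,R)-S(z_Q,R)|\le1$, by (2.3);
- replacing $W$ by $\mu$ changes the last integral by at most $1$, by Lemma 2.1.

By Fubini's theorem and Markov's inequality, the points where one of these fails have area less than $e^{-3\ell}$, except with probability $e^{5\ell-\ell^2}$. At any remaining point of our set, Proposition 4.1 and (4.10) give
$$\sigma^{-1}\partial_1(\psi*\eta_s)(x)\ge e_1\cdot S(z_Q,R)+2N+2\sqrt N-C.$$
The left side is an average of $\partial_1\psi/\sigma$ over a subset of $Q$, so it is at most $F(Q,e_1)+Ch$.

With $w_0=2\sqrt N-101\log\ell$, we obtain
$$\mathbb P(\Lambda_Q^*>2\ell+w_0)\ge c\ell^{-4}|Q|R^{-2}e^{-4\sqrt N}.$$
Integrating over $[w_0-1,w_0]$ in (5.4) gives $c_Q\ge\ell^{-C}|Q|/R^2$. The discs of the first stage cover a fraction $\pi/16$ of a block, so $c_T\ge\ell^{-C}$.

*The bound on $Z_k$.* Let $i=\lceil3\log k\rceil$ and $N=k-i$. Choose $ck^6$ discs of radius $e^{-i}$ in $\mathbb T$ whose doubles are disjoint. Scale each to unit radius, and apply Lemma 8.1 with $w=-\sqrt N$. The resulting events are independent. So with probability at least $1-e^{-ck^2}$, one of the discs contains a set $A$ as in the lemma, of area at least $ck^{-2}e^{-2k+2\sqrt N}$.

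Let
$$V(x)=S_k^W(x)-\int_{e^{-k}\le|x-\xi|<e^{-i}}K(x-\xi)\,W(d\xi).$$
This Gaussian field has variance at most $Ci$, and $\mathbb E|V(x)-V(x')|^2\le Ce^i|x-x'|$. By the Dudley and Borell–TIS inequalities, $\sup|V|\le C\log k$ with probability at least $1-k^{-2}$.

On both events, $2k-|S_k^W|=\sqrt N+O(\log k)$ throughout $A$. Hence $Z_k\ge k^{-C}$. ∎

## 9. A fixed number of points

*Proof of Proposition 3.4.* Take an i.i.d. uniform sequence in $\mathbb T_L$ and an independent Poisson variable $N$ of mean $n$. Let $\mu$, $\mu_n$ and $\mu^-$ consist of its first $N$, $n$ and $\min(N,n)$ points. Let $\mathcal D$ be the set of points that belong to exactly one of $\mu$ and $\mu_n$. With probability at least $1-T^{-2}$ we have $|\mathcal D|\le LT$, and we work on this event.

Since $\mathbb P(N=n)\ge c/L$, statements that hold w.o.p. for $\mu$ also do so for $\mu_n$. Put $r=T^{9/10}$. By Lemma 2.2 and (6.1), w.o.p. both configurations are tame and every $z\in\mathbb L$ is $r$-regular for both.

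We compare the two values of $F(B(z,1))$. By Proposition 4.1, each equals $|\nabla u_r(z)|/\sigma+O(r)$ for the corresponding $u$. Given $N$, the two values of $\kappa\nabla u_r(z)$ differ by a sum over $\mathcal D$ of independent centered terms, bounded by $C/r$ and of total variance at most $1$. By Bernstein's inequality, w.o.p. the two values of $F(B(z,1))$ differ by $O(r)$ for all $z\in\mathbb L$.

In the same way, w.o.p. the two values of $S(z,R)$ differ negligibly. By Theorem 3.1, so do the two values of $F(B(z,1))$, provided that $B(z,R)$ misses $\mathcal D$.

Let $\mathcal H$ be the set of $z\in\mathbb L$ at which $F(B(z,1))>1.85\,t$ for $\mu^-$. At these points $F(B(z,1))>1.8\,t$ for $\mu$. By (6.3), (2.2) and Lemma 6.1(i), the expected number of points with the latter property is at most $CL^2\sqrt t\,e^{2t-3.6t}$. So $|\mathcal H|\le L^{1/2}$, except with probability $L^{-1/20}$.

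Given $N$ and $\mu^-$, the points of $\mathcal D$ are uniform. When $|\mathcal H|\le L^{1/2}$, one of them falls within distance $R$ of $\mathcal H$ with probability at most $CTR^2L^{-1/2}$. Suppose that none does. Every $z$ at which either value of $F(B(z,1))$ exceeds $1.9\,t$ belongs to $\mathcal H$, and there the two values differ negligibly.

Thus, if $D(\mu)/\sigma>m_t-\log t$, the two values of $M$ differ negligibly. The proposition follows from (5.1). ∎

## Appendix: List of symbols

| Symbol | Meaning | Defined in |
|---|---|---|
| $\sigma$, $m_t$ | normalization and centering | (1.1) |
| $\Psi_k$, $Z_k$ | weight and approximate shift | (1.2) |
| $\psi$, $\varphi$, $D(\mu)$ | potentials and maximal displacement | §1.1 |
| $S(x,\rho)$, $S_j$, $a_j$ | force and its distance below $2j$ | (1.4) |
| $\ell,R,R',R_1,\omega,H,h$ | scales determined by $T$ and $\beta$ | (2.1) |
| $b$, $b^\circ$ | discrepancies | §2.3 |
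| $F$, $M$, $\Lambda_Q$, $\Lambda_Q^*$ | difference quotients and their local parts | §5.1 |
| $I_Q$, $\Xi$ | indicators of extremal discs and their sum | (5.3) |
| $p_Q$, $q_Q$, $c_T$ | conditional mean, its approximation, and the constant | §5.1 |
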